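# Rank Two Local Systems with Rational Traces and Fake Elliptic Curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a conjecture of Krishnamoorthy. On a smooth projective curve over a finite field, every irreducible rank two local system with cyclotomic determinant, rational Frobenius traces, and infinite geometric monodromy comes from a family of fake elliptic curves. This extends a theorem of Drinfeld to the case without a place of bad reduction. We construct Hecke correspondences on the curve as loci along which divisor classes on surfaces of shtukas deform, and we lift them canonically to characteristic zero.

As an application, we remove the bad reduction hypothesis from a theorem of Snowden and Tsimerman on curves over number fields.

**Key words**: local systems, $p$-divisible groups, $F$-isocrystals, canonical lifts, shtukas, Hecke correspondences, and Shimura curves.

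**MSC 2020**: 11G10, 11G18, 11R39, 14F20, 14F30, 14G35, and 14L05.

## 1. Introduction

Let $q$ be a power of a prime $p$, and let $\ell\ne p$ be a prime. A lisse $\overline{\mathbf Q}_\ell$-sheaf $L$ on a smooth, geometrically connected curve over $\mathbf F_q$ is *of elliptic type* if:

**(i)** it is irreducible of rank $2$ and $\det L\simeq\overline{\mathbf Q}_\ell(-1)$;

**(ii)** its Frobenius trace $a_v$ is rational at each closed point $v$;

**(iii)** its geometric monodromy is infinite.

By Deligne's theorem, the geometric monodromy group is then $SL_2$. A *fake elliptic curve* is an abelian scheme of relative dimension $2$ with an action of a maximal order in an indefinite quaternion division algebra over $\mathbf Q$. We say that $L$ *comes from* an abelian scheme $A$ if the sheaf $H^1(A,\overline{\mathbf Q}_\ell)$ is isomorphic to $L^{\oplus\dim A}$.

**1.1. Main Theorem.** *Let $C$ be a smooth, projective, geometrically connected curve over $\mathbf F_q$. Each sheaf $L$ of elliptic type on $C$ comes from a fake elliptic curve over $C$, whose quaternion algebra is split at $p$.*

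This is [Kr, Conj. 1.2]. It holds for all $p$.

**1.2. Corollary.** *Each sheaf of elliptic type on a smooth, geometrically connected curve over $\mathbf F_q$ comes from an elliptic curve or from a fake elliptic curve.*

Thus the Eichler–Shimura construction for rational cusp forms of infinite geometric monodromy over a global function field needs no Steinberg place.

**1.3. Corollary.** *Let $F$ be a number field, and let $\mathcal U$ be a smooth curve over $O_F[1/N\ell]$ with geometrically connected fibres. Let $L$ be a lisse $\overline{\mathbf Q}_\ell$-sheaf on $\mathcal U$ that satisfies (i) and (ii) and has geometric monodromy group $SL_2$ on $\mathcal U_F$. Then $L|_{\mathcal U_F}$ comes from an elliptic curve or from a fake elliptic curve.*

**1.4. On literature.** If $L$ has infinite monodromy around a point at infinity, Corollary 1.2 is due to Drinfeld (see [ST, Prop. 19 and Rem. 20]) and Corollary 1.3 is the main theorem of [ST]. Drinfeld modular curves do not see everywhere unramified sheaves, and that case had remained open.

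Krishnamoorthy [Kr] attached a $p$-divisible group to $L$. Using the canonical lifts of [Moc] and [Xi] and the arithmeticity criterion of [Ma], he showed that $C$ is the reduction of a Shimura curve if this group is everywhere versal and $C$ has a suitable étale correspondence. Section 6 begins with his argument. Our main task is to construct the correspondences and a versal curve.

Krishnamoorthy and Pál [KP] conjectured a version for arbitrary trace fields. We do not prove that version.

**1.5. On the proof.** The sheaf $L\boxtimes L^\vee$ occurs in the second cohomology of a family of surfaces over $C\times C$. The identity and the Frobenius endomorphism of a fibre of $L$ are classes of explicit divisors (Section 3). These divisors underlie the creation operators of [VL], and Formula (1) below is an instance of the relation "$S=T$" of that paper.

A rational combination of the two classes stays horizontal along a formal curve described by Serre–Tate theory. Hypothesis (ii) is what makes this locus a curve. By Morrow's theorem [Mo] the divisor deforms along it, and this forces the formal curve to be algebraic (Section 4). Section 5 constructs a versal quotient of $C$. Section 6 lifts it and applies superrigidity. Section 7 proves the corollaries.

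## 2. Preliminaries

**2.1. Conventions.** Let $k:=\overline{\mathbf F}_q$ and $W:=W(k)$. The letter $\lambda$ denotes any prime, possibly $p$. We fix field isomorphisms $\overline{\mathbf Q}_\ell\simeq\overline{\mathbf Q}_\lambda$. For a smooth projective surface $X$ over $k$, let $N(X)$ be its Néron–Severi group modulo torsion. The intersection form is non-degenerate on $N(X)$, so $N(X)\otimes\overline{\mathbf Q}_\lambda$ injects into $\lambda$-adic cohomology (crystalline cohomology if $\lambda=p$).

**2.2. On $p$-divisible groups.** We use three standard facts.

**(a)** Over a connected smooth $k$-variety or a complete local noetherian $k$-algebra, a homomorphism is determined by its fibre at one closed point.

**(b)** Over a smooth $k$-variety the Dieudonné functor is fully faithful, and homomorphisms extend uniquely from the generic point ([BM], [dJ]).

**(c)** Let $D$ be a $p$-divisible group over an affine scheme on which $p$ is nilpotent. Its lifts across a square zero ideal $J$ with $pJ=0$ exist, have no non-trivial automorphisms, and form a torsor under $\mathrm{Lie}(D)\otimes \mathrm{Lie}(D^\vee)\otimes J$. Automorphisms of the thickening act on this torsor through the Kodaira–Spencer map ([Il, §4]).

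**2.3. Lemma.** *Let $L$ be as in Corollary 1.2 or 1.3. Let $K$ be the function field of the curve and $F$ its field of constants. Suppose that over a finite extension of $K\overline F$, the sheaf $L$ comes from an abelian surface $A_1$ on which a quaternion algebra over $\mathbf Q$ acts up to isogeny. Then the conclusion of that corollary holds.*

**Proof:** The surface $A_1$ and the action are defined over a finite extension $K_1$ of $K$. After enlarging $K_1$ we have $H^1(A_1)=L\otimes M$, where $M$ is a two dimensional representation of the Galois group of the constants. It commutes with the quaternion algebra, so it is given by a character. Comparing determinants shows that this character has finite order, and we enlarge $K_1$ to kill it. Replacing $A_1$ by a Frobenius twist, we can assume that $K_1/K$ is separable. Then $L$ occurs in $H^1(A)$ for some simple factor $A$ of the Weil restriction of $A_1$ to $K$.

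Let $Z$ be the centre of $\mathfrak B:=\mathrm{End}^0(A)$, and let $m^2:=[\mathfrak B:Z]$. By the isogeny theorems of Zarhin, Mori, and Faltings,
$$H^1(A)=\bigoplus_{\tau:Z\to\overline{\mathbf Q}_\ell}V_\tau^{\oplus m},$$
with the $V_\tau$ irreducible and pairwise non-isomorphic. The Frobenius traces of $V_\tau$ are the images under $\tau$ of elements of $Z$ that do not depend on $\tau$. One $V_\tau$ is $L$, so (ii) gives $Z=\mathbf Q$ and $H^1(A)=L^{\oplus m}$.

By Albert's classification, $m\le2$. If $\mathfrak B$ were a definite quaternion algebra, a polarization would give an invariant symmetric form on $L$, which is impossible. So $A$ is isogenous to an elliptic curve or to a fake elliptic curve. It has good reduction by the Néron–Ogg–Shafarevich criterion. □

**2.4. The basic setting.** Until Section 7, $C$ and $L$ are as in the Main Theorem. By Lemma 2.3 we may replace $C$ by a finite cover and enlarge $\mathbf F_q$. We assume that $q$ is a square.

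By [Kr, §1], there is a $p$-divisible group $D$ over $C$ of height $2$ and dimension $1$ with Frobenius traces $a_v$. It is generically versal, and it has both ordinary and supersingular fibres.

Let $\mathcal L_p$ be the covariant Dieudonné $F$-isocrystal of $D$, with coefficients in $\overline{\mathbf Q}_p$. For $\lambda\neq p$, let $\mathcal L_\lambda$ be the dual of the $\lambda$-adic companion of $L$ ([LL2]). Companions of irreducible objects are irreducible ([Ke2]). So each $\mathcal L_\lambda$ stays irreducible on all finite covers of $C$, and for $\lambda\ne p$ its geometric monodromy group is $SL_2$. On $C\times C$ we put
$$\mathcal H_\lambda:=\mathcal Hom(\mathrm{pr}_1^*\mathcal L_\lambda,\mathrm{pr}_2^*\mathcal L_\lambda).$$

After passing to an étale cover and enlarging $\mathbf F_q$, we can assume two more things:

- $\mathcal L_\ell$ has a lattice $T$ with $T/\ell^2T$ constant;
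- there is an ordinary point $z_0\in C(\mathbf F_q)$. In particular $a_{z_0}\ne0$.

For $z\in C(k)$, the classifying map $\widehat C_z\to\mathrm{Def}(D_z)\simeq\mathrm{Spf}\,k[[s]]$ is finite and separable. Let $\Sigma\subset C(k)$ be the finite set formed by $z_0$, the supersingular points, and the points at which this map is not an isomorphism.

An isomorphism $f:D_z\to D_{z'}$ lifts precisely over
$$\widehat R_f:=\widehat C_z\times_{\mathrm{Def}(D_z)}\widehat C_{z'}.$$
This formal curve is finite, flat, and generically étale over each factor, hence reduced. It has only one branch unless $(z,z')\in\Sigma\times\Sigma$.

Let $\Delta_0\subset C\times C$ be the diagonal, and let $\Delta_1$ be the graph of the $q$-Frobenius morphism. Relative Frobenius gives a section $\mathrm{Fr}$ of $\mathcal H_\lambda|_{\Delta_1}$. Its value at $u_0:=(z_0,z_0)$ has characteristic polynomial $t^2-a_{z_0}t+q$ and is not a scalar.

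By [Dr], there is a non-zero cusp form $\varphi$ on the set of rank two bundles on $C$ that is invariant under twists by line bundles and satisfies $T_v\varphi=a_v\varphi$ for all $v$. By (ii) we can take it with values in $\mathbf Z$.

## 3. Surfaces attached to $L$

**3.1. Shtukas.** Let $S\to C\times C$ be the stack of rank two shtukas $E\hookrightarrow E'\hookleftarrow{}^\tau E$, modulo twists by a fixed line bundle of degree one. It is a smooth, separated Deligne–Mumford stack of relative dimension $2$, and it is the union of the finite type truncations $S^\mu$. The Hecke operators at a closed point $v$ act by finite étale correspondences over $(C\setminus v)^2$. We recall three results.

**(a)** Over $(C\setminus v)^2$, the coarse space of $S^\mu$ is quasi-projective ([Va, Prop. 2.16]).

**(b)** For large $\mu$, the stack $S^\mu$ is open in the stack $\overline S^\mu$ of iterated shtukas. This is an Artin stack with finite stabilizers, smooth and proper over $C\times C$. In rank two its boundary is a divisor that is smooth over $C\times C$ ([LL1]; see also [LL3, §3.1]).

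An iterated shtuka consists of vector bundles on the curve, a line bundle on the base, and maps between them. Taking sections of high twists, we get a vector bundle on $\overline S^\mu$ on which the stabilizer group schemes act faithfully.

**(c)** Let $V:=\varinjlim_\mu H^2_c(S^\mu_{\bar\eta},\overline{\mathbf Q}_\ell(1))$, where $\bar\eta$ is a geometric generic point of $C\times C$. There is a constant term map from $V$ to the cohomology of shtukas for the diagonal torus. It is Hecke equivariant via the Satake transform, and its kernel $V^{\rm cusp}$ is finite dimensional ([Xu]). The generalized eigenspace $V_\varphi\subset V^{\rm cusp}$ for the eigenvalues of $\varphi$ is isomorphic to $L\boxtimes L^\vee\simeq\mathcal H_\ell$ ([LZ, Cor. 2.1], refining results of Drinfeld and of [LL2]).

**3.2. Lemma.** *Let $\mathbf T$ be the $\overline{\mathbf Q}_\ell$-algebra of Hecke operators outside a given finite set of closed points. There is $h\in\mathbf T$ with $h\varphi=\varphi$ that acts on $V$ as a projector onto $V_\varphi$.*

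**Proof:** On the target of the constant term map, $\mathbf T$ acts through a homomorphism to the group algebra of $\mathrm{Pic}(C)^2$. This group algebra is integral over the image of $\mathbf T$.

Suppose that the kernel of this homomorphism annihilates $\varphi$. Then the eigencharacter of $\varphi$ extends to the group algebra, and $L$ has almost everywhere the traces of a sum of two characters. This contradicts (i).

So some $h_1$ in the kernel fixes $\varphi$, and $h_1V\subset V^{\rm cusp}$. By the Chebotarev theorem, some $h_2\in\mathbf T$ acts on $V^{\rm cusp}$ as the projector onto $V_\varphi$. As $V_\varphi$ is irreducible, $\mathbf T$ acts on it by scalars. Thus $h:=h_2h_1$ works. □

**3.3. Lemma.** *Let $P\subset(C\times C)(k)$ be finite and let $\mu$ be large. Over some finite field there exist an open $U\supset P$, a smooth projective family of surfaces $X\to U$, and a finite flat $U$-morphism $\pi:X\to\overline S^\mu_U$ of constant degree $d>0$.*

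**Proof:** Choose $v$ with $P\subset U_0:=(C\setminus v)^2$. Let $\mathcal X:=\overline S^\mu_{U_0}$, and let $\partial$ be its boundary. We first show that the coarse space of $\mathcal X$ is projective over a neighbourhood of $P$.

By 3.1(a), some line bundle on $S^\mu_{U_0}$ has sections that define an immersion of its coarse space into a projective space over $U_0$. As $\mathcal X$ is regular, we can extend this bundle to a line bundle $H$ on $\mathcal X$ so that the sections extend and do not all vanish on any component $\partial_i$ of $\partial$.

The degree of $H$ is constant on the connected components of the geometric fibres of $\partial_i\to U_0$. It is non-negative, as one sees on the generic fibre. Let $N$ be the sum of the $\partial_i$ for which it is zero.

Let $u\in P$. The bundle $H$ has positive degree on each curve of $\mathcal X_u$ not contained in $\partial_u$. So it is nef and big on $\mathcal X_u$, and its curves of degree zero are the components of $N_u$. These are disjoint, and they have negative self-intersection by the Hodge index theorem. (Such numerical statements can be checked on a smooth projective surface that covers a component of $\mathcal X_u$.)

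For small rational $\varepsilon_0>0$ the class $H-\varepsilon_0N$ is big, so it is positive on all but finitely many curves. Hence for smaller $\varepsilon>0$, the class $H-\varepsilon N$ has positive square on each component and positive degree on every curve. A multiple of it descends to the coarse space. By the Nakai–Moishezon criterion, that multiple is relatively ample near $P$.

We now use the construction of [KV]. Let $\mathcal V$ be a vector bundle on $\mathcal X$, of constant rank $r$, on which the stabilizers act faithfully. Let $\mathcal P$ be the threefold fibre product over $\mathcal X$ of the bundle of lines in $\mathcal V^{\oplus r}\oplus\mathcal O$. Its coarse space is projective near $P$. The open locus where one of the three coordinates is a frame of $\mathcal V$ has trivial stabilizers, and its complement has codimension $3$ in each fibre.

Cut the coarse space of $\mathcal P$ by $3r^2$ general hypersurfaces of large degree. Over each $u\in P$ we get a surface that lies in the above open locus and is smooth by Bertini's theorem. It is finite over $\mathcal X_u$, because containing a given positive dimensional subvariety imposes more than two conditions on such a hypersurface. These properties persist over an open $U\supset P$. The resulting map to $\mathcal X_U$ is flat, being a relative complete intersection with finite fibres. □

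**3.4. Two divisors.** Let $\mathcal Z_0$ be the stack of pairs $E\hookrightarrow E'$, an elementary modification at a point $x$, with $E$ defined over $\mathbf F_q$. The isomorphism ${}^\tau E\simeq E$ makes such a pair a shtuka over $\Delta_0$.

Let $\mathcal Z_1$ be the stack of such pairs with $E'$ defined over $\mathbf F_q$. The map ${}^\tau E\hookrightarrow{}^\tau E'\simeq E'$ makes such a pair a shtuka over $\Delta_1$.

The components of $\mathcal Z_0$ and $\mathcal Z_1$ are indexed by the rational bundles $E$ and $E'$, respectively. Each is a $\mathbf P^1$-bundle over $C$ modulo a finite group, and is finite over $S$. We weight these components by $\varphi(E)$ and $\varphi(E')$, and push forward. As $\varphi$ has finite support modulo twists, we get divisors $Z_i$ on $S|_{\Delta_i}$ whose supports are proper over $\Delta_i$.

A Hecke modification, away from the legs, of a shtuka in $\mathcal Z_i$ is again in $\mathcal Z_i$. It corresponds to a Hecke modification of the rational bundle. So the compactly supported class of $Z_i$ is a Hecke eigenvector with the eigenvalues of $\varphi$.

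Over $u_0$, the fibre product $\mathcal Z_0\times_S\mathcal Z_1$ classifies modifications $E\hookrightarrow E'$ at $z_0$ with compatible Frobenius structures on $E$ and $E'$. It is therefore the discrete, reduced groupoid of such modifications defined over $\mathbf F_q$. Hence, on $S_{u_0}$,
$$Z_0\cdot Z_1=\sum_{E\subset E'}\frac{\varphi(E)\varphi(E')}{|\mathrm{Aut}(E\subset E')|}=a_{z_0}\sum_{E'}\frac{\varphi(E')^2}{|\mathrm{Aut}(E')|}\ne0.\tag{1}$$

For a smooth projective family $X\to U$, let $R^2_\lambda$ be its second relative $\lambda$-adic or crystalline cohomology, twisted by $(1)$, with coefficients in $\overline{\mathbf Q}_\lambda$.

**3.5. Theorem.** *Let $P\supset\Sigma\times\Sigma$ be a finite subset of $(C\times C)(k)$. There exist an open $U\supset P$, a smooth projective family of surfaces $X\to U$, direct summands $H_\lambda\subset R^2_\lambda$, and isomorphisms $j_\lambda:H_\lambda\to\mathcal H_\lambda|_U$ with the following properties.*

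**(a)** *For $u\in U(k)$, the space $\Lambda_u$ of elements of $N(X_u)_{\mathbf Q}$ whose class lies in $H_\lambda$ does not depend on $\lambda$. The intersection form is negative definite on it.*

**(b)** *There exist divisors $\xi_i$ on $X|_{\Delta_i\cap U}$ for $i=0,1$, and $c\in\mathbf Q^\times$, such that for all $\lambda$ their classes lie in $H_\lambda$ and satisfy $j_\lambda(\xi_0)=1$ and $j_\lambda(\xi_1)=c\,\mathrm{Fr}$.*

We call such data a *model*.

**Proof:** Choose $h$ as in Lemma 3.2, supported away from the coordinates of the points of $P$. We work over the open set where the legs avoid the support of $h$.

By 3.1(b), the sheaves $H^2_c(S^\mu,\overline{\mathbf Q}_\ell(1))$ are lisse. The classes of $Z_0$ and $Z_1$ are fixed by $h$, so in the inductive limit they lie in $V_\varphi$. Hence for large $\mu$ we can regard $V_\varphi$ as a lisse subsheaf of $H^2_c(S^\mu,\overline{\mathbf Q}_\ell(1))$ that contains these classes.

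Take $U$, $X$, $\pi$, $d$ from Lemma 3.3. Put $X^\circ:=\pi^{-1}(S^\mu)$ and $\xi_i:=\pi^*Z_i$. Pull back gives a map $\iota:V_\varphi\to R^2_\ell$. By (1), we have $\xi_0\cdot\xi_1\ne0$ at $u_0$. So $\iota$ is non-zero, hence injective. Let $H_\ell$ be its image. As $\mathcal H_\ell$ stays irreducible on finite covers, $H_\ell$ is orthogonal to $N(X_{\bar\eta})$.

*An algebraic projector.* Let $\Pi$ be the projector onto the orthogonal complement of $N(X_{\bar\eta})$. It is induced by a cycle on $X\times_UX$ with rational coefficients. Pull back to $X^\circ\times_UX^\circ$ the correspondences that define $h$, and take closures. This gives a cycle $\Theta_0$ on $X\times_UX$ with coefficients in $\overline{\mathbf Q}_\ell$. For $y\in H^2_c(X^\circ_{\bar\eta})$ we have
$$(\Theta_0y)|_{X^\circ}=\pi^*(h\,\pi_*y)|_{X^\circ}.$$

Put $\Theta:=\Pi\Theta_0\Pi$. Each class in the image of $\Pi$ is orthogonal to the components of $X\setminus X^\circ$, so it comes from $H^2_c(X^\circ_{\bar\eta})$. Each class that vanishes on $X^\circ$ is a combination of these components, so it is killed by $\Pi$. The displayed formula therefore shows that $\Theta$ maps $R^2_\ell$ into $H_\ell$ and acts on $H_\ell$ as multiplication by $d$.

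*The other realizations.* Using 2.1, let $\Theta$ act on each $R^2_\lambda$, and let $H_\lambda$ be its generalized eigenspace for $d$. By [KM, Thm. 2], the traces on $H^2$ of algebraic correspondences of a closed fibre do not depend on $\lambda$. Apply this to products of powers of $\Theta$ and of Frobenius. It follows that $H_\lambda$ and $\mathcal H_\lambda$ have the same Frobenius polynomials.

The $F$-isocrystal $R^2_p$ is overconvergent ([Am]), and so are its direct summands ([Ke1]). As $\mathcal H_\lambda|_U$ is irreducible, the Chebotarev theorem ([Ab, Prop. A.4.1] for $\lambda=p$) gives isomorphisms $j_\lambda$.

The class of $\xi\in N(X_u)_{\mathbf Q}$ lies in $H_\lambda$ if and only if $(\Theta-d)^4\xi=0$ in $N(X_u)\otimes\overline{\mathbf Q}_\lambda$. This condition does not depend on $\lambda$. Such a $\xi$ is orthogonal to an ample class on each component of $X_u$. So (a) follows from the Hodge index theorem.

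By Schur's lemma, $j_\lambda(\xi_0)$ is a non-zero scalar, and we rescale $j_\lambda$ to make it $1$. Likewise $j_\lambda(\xi_1)=c_\lambda\mathrm{Fr}$. By irreducibility, the cup product corresponds to $(f,g)\mapsto\kappa_\lambda\mathrm{tr}(f'g)$ for a scalar $\kappa_\lambda$, where $f'$ is the adjugate of $f$. At $u_0$ this gives
$$\xi_0^2=2\kappa_\lambda,\qquad \xi_0\cdot\xi_1=\kappa_\lambda c_\lambda a_{z_0}\neq0.$$
So $c_\lambda$ is rational, non-zero, and independent of $\lambda$. □

## 4. Algebraization

From now on we work over $k$.

**4.1. Definitions.** An *arrow* over $u=(z,z')$ consists of isomorphisms $f:D_z\to D_{z'}$ and $g_\lambda:\mathcal L_{\lambda,z}\to\mathcal L_{\lambda,z'}$ for all $\lambda\ne p$.

A *link* is a connected smooth projective curve $B$ with non-constant maps $\pi_1,\pi_2:B\to C$ and isomorphisms
$$\alpha:\pi_1^*D\to\pi_2^*D,\qquad\beta_\lambda:\pi_1^*\mathcal L_\lambda\to\pi_2^*\mathcal L_\lambda\quad(\lambda\ne p).$$
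Each point of $B$ gives an arrow $(f,(g_\lambda))$ and a branch of $\widehat R_f$.

Fix a model. An arrow over $u\in U(k)$ is *algebraic* if some $\xi\in\Lambda_u$ satisfies $j_p(\xi)=f$ and $j_\lambda(\xi)=g_\lambda$ for all $\lambda\neq p$. Each one of these equations determines $\xi$. The arrow is *integral* if moreover $\xi^2=\xi_0^2$ and the class of $\xi$ comes from $H^2(X_u,\mathbf Z_\lambda(1))$ for all $\lambda\ne p$. The identity arrows over $U$ are integral.

**4.2. Lemma.** *If two links have points that give the same arrow and the same branch, then they have the same set of arrows.*

**Proof:** The fibre product of the two links over $C\times C$ contains an irreducible curve through the given pair of points. Its normalization surjects onto both links. On it the two systems of isomorphisms agree at one point, hence everywhere. □

**4.3. Morrow's theorem.** Let $X$ be smooth and proper over $k[[t]]$, and let $\xi$ be a line bundle on its special fibre. By [Mo, Thm. 0.5], some power of $\xi$ lifts to $X$ if $c_1(\xi)$ lifts to $H^2_{\rm crys}(X/W)[1/p]^{\phi=p}$.

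It suffices that $c_1(\xi)$ extend to a horizontal section of $M^2[1/p]$ on which $\phi=p$, where $M^i:=H^i_{\rm crys}(X/W[[t]])$. Indeed, $H^2_{\rm crys}(X/W)$ surjects onto the horizontal sections of $M^2$, and the kernel is a quotient of $M^1dt$. On $M^1dt$ the operator $\phi/p$ is $m\,dt\mapsto\phi(m)t^{p-1}dt$, which is topologically nilpotent. So $1-\phi/p$ is surjective there, and any lift can be corrected to one on which $\phi=p$.

**4.4. Theorem.** *Let $(f,(g_\lambda))$ be an algebraic arrow, and let $\mathfrak b$ be a branch of $\widehat R_f$. There is a link with a point that gives this arrow and this branch, all of whose arrows over $U$ are algebraic. They are integral if the given arrow is.*

**Proof:** Let $\xi\in\Lambda_u$ be the class of the arrow, and let $b:\mathrm{Spec}\,k[[t]]\to U$ parametrize $\mathfrak b$. The isomorphism $f$ lifts over $k[[t]]$. Via $j_p$, its lift gives a horizontal, Frobenius invariant section of $b^*R^2_p$ that extends the class of $\xi$. We remove the coefficients by a $\mathbf Q_p$-linear retraction $\overline{\mathbf Q}_p\to\mathbf Q_p$. By 4.3, for some $n>0$ the class $n\xi$ is the restriction of a line bundle $\mathcal M$ on $b^*X$.

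Spread $\mathcal M$ out. We get a normal affine variety $Z$ over $U$, a dominant $U$-morphism $\mathrm{Spec}\,k[[t]]\to Z$, and a line bundle on $X_Z$ that induces $\mathcal M$. Let $w\in Z(k)$ be the image of the closed point.

The $\ell$-adic class of this line bundle lies in $H_\ell$ at $w$, hence everywhere. It gives a non-zero section of $\mathcal H_\ell$ over $Z$. But the geometric monodromy of $\mathcal H_\ell$ is that of $SL_2\times SL_2$, so no open subgroup of $\pi_1(U)$ has a non-zero invariant. Therefore $Z\to U$ is not dominant. The closure of its image is an irreducible curve that has $\mathfrak b$ as a branch. The variety $Z$ maps to the normalization of this curve, and $w$ maps to the point defined by $\mathfrak b$.

Choose an irreducible curve in $Z$ through $w$ that is not contracted in $U$. Let $B$ be its smooth projective model, and let $b_0\in B$ lie over $w$. The completion $\widehat B_{b_0}$ maps onto $\mathfrak b$, so both projections $\pi_i:B\to C$ are non-constant. Let $B'\subset B$ be the inverse image of $U$. As $X_{B'}$ is regular, our line bundle extends to it.

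Divide the classes of this line bundle by $n$ and apply the $j_\lambda$. For $\lambda\ne p$ we get homomorphisms $\beta_\lambda$. They extend to $B$ and are isomorphisms, because they equal $g_\lambda$ at $b_0$. For $\lambda=p$, 2.2(b) gives
$$\alpha\in\mathrm{Hom}(\pi_1^*D,\pi_2^*D)\otimes_{\mathbf Z_p}\overline{\mathbf Q}_p$$
with value $f$ at $b_0$. By 2.2(a), $\alpha$ has coefficients in $\mathbf Q_p$, and over $\widehat B_{b_0}$ it equals the lift of $f$. Thus $\alpha$ is an isomorphism at the generic point of $B$. By 2.2(b), it is an isomorphism on $B$.

The fibres of the line bundle show that all arrows over $U$ are algebraic. Self-intersection and $\lambda$-adic integrality are constant along $B'$. □

**4.5. Lemma.** *There are only finitely many integral arrows over a given $u\in U(k)$.*

**Proof:** Let $\xi$ be the class of such an arrow. Its intersection numbers with $N(X_u)$ lie in $\mathbf Z[1/p]$. The map $j_p$ is injective on $\Lambda_u\otimes\mathbf Q_p$, and $j_p(\xi)$ lies in the compact group $\mathrm{Hom}(D_z,D_{z'})$. So all such $\xi$ lie in one lattice of $\Lambda_u$. They have the same square, and the form is definite. □

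## 5. The versal curve

Let $R$ be the smallest set of arrows that contains the identity arrows and that contains all arrows of a link as soon as it contains one of them. It does not depend on a model. Each arrow of $R$ is reached from the diagonal by a chain of links in which consecutive links share an arrow.

**5.1. Lemma. (a)** *For every model, the arrows of $R$ over $U$ are integral.*

**(b)** *The set $R$ is the union of the sets of arrows of finitely many links.*

**(c)** *The set $R$ is a groupoid, and it has at most one arrow over each point of $C\times C$.*

**Proof:** We prove (a) by induction along a chain. Suppose that the assertion holds for a link $B$, and that $B'$ shares an arrow with $B$. If this arrow lies over $U$, then the assertion holds for $B'$ by Theorem 4.4 and Lemma 4.2. Otherwise the arrow does not lie over $\Sigma\times\Sigma$, so its formal curve has a single branch. Then $B$ and $B'$ have the same arrows by Lemma 4.2.

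Each link surjects onto $C$, so it has an arrow over a pair of supersingular points. By (a) and Lemma 4.5, $R$ has finitely many such arrows. Each of them has finitely many branches. So (b) follows from Lemma 4.2.

By symmetry, $R$ is stable under inversion. Let $R'$ be the set of $a\in R$ such that $b\circ a\in R$ for all composable $b\in R$. It contains the identities. Suppose that a link $B$ has an arrow $a\in R'$. Let $a'$ be another arrow of $B$, and let $b'\in R$ be composable with $a'$. Choose a link $B_1$ that has the arrow $b'$.

Take the normalization of a component of $B\times_CB_1$ through the point that gives $(a',b')$. By composition it is a link, and it surjects onto $B$. So it has an arrow $b\circ a$ with $b\in R$, and this arrow is in $R$. Therefore $b'\circ a'\in R$, and $a'\in R'$. Thus $R'=R$, and $R$ is a groupoid.

By (b), the arrows of $R$ over $(z,z)$ form a finite group. Their components $g_\ell$ preserve $T$ and are congruent to $1$ modulo $\ell^2$, since these conditions propagate along links. Being of finite order, they are equal to $1$. Choose a model with $(z,z)\in U$. By (a), each of these arrows has the class $\xi_0$, so it is the identity. □

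**5.2. Proposition.** *There is a finite morphism $C_k\to Y$ to a smooth projective curve such that $D$ and all $\mathcal L_\lambda$ with $\lambda\ne p$ descend to $Y$, and $D$ is versal at every point of $Y$.*

**Proof:** By Lemma 5.1, we can view $R$ as a reduced closed curve in $C\times C$. Let $r\in R(k)$ have the arrow $(f,(g_\lambda))$. Each branch of $R$ at $r$ is a branch of $\widehat R_f$. The converse follows from Lemma 5.1(a) and Theorem 4.4, applied to a model with $r\in U$. So the completion of $R$ at $r$ is $\widehat R_f$.

Therefore $R$ is finite, flat, and generically étale over each factor. It follows that $R\times_CR$ is reduced, so $R$ is a finite flat equivalence relation. Its quotient $Y$ is a proper curve. It is normal because $C\to Y$ is faithfully flat.

The isomorphisms $\alpha$ of the links descend to $R$. To see this, write their restrictions to $D[p^m]$ as matrices. At each point over $r$, the entries are pulled back from the completed local ring of $R$ at $r$, where they describe the unique lift of $f$. By faithful flatness they are regular functions on $R$.

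The $\beta_\lambda$ descend to $R$ because their values depend only on the point of $R$. The cocycle conditions hold at closed points, hence everywhere by 2.2(a). So $D$ and the $\mathcal L_\lambda$ descend to $Y$.

Let $y\in Y(k)$. The arrows of $R$ identify the spaces $\mathrm{Def}(D_z)$ for all $z$ above $y$. The finite flat maps from $\coprod_z\widehat C_z$ to $\widehat Y_y$ and to $\mathrm{Def}(D_z)$ define the same equivalence relation. So $\widehat Y_y\to\mathrm{Def}(D_z)$ is an isomorphism. □

We define links on $Y$ as in 4.1. Such a link is *étale* if $\pi_1$ and $\pi_2$ are étale.

**5.3. Proposition.** *There are infinitely many étale links on $Y$ with distinct images in $Y\times Y$.*

**Proof:** For large $n$, the class $\xi_0+p^n\xi_1\in\Lambda_{u_0}$ defines an algebraic arrow, all of whose components are $1+p^nc\,\mathrm{Fr}$. Theorem 4.4 gives a link $B_n$ through this arrow. We view it as a link on $Y$.

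The images of the $B_n$ form an infinite set. Otherwise two of them, $B_m$ and $B_n$, would give the same branch of the same curve at the image of $u_0$. On a common cover their isomorphisms $\beta_\ell$ would be proportional, by Schur's lemma. Then $1+p^mc\,\mathrm{Fr}$ and $1+p^nc\,\mathrm{Fr}$ would be proportional. This is impossible, as $\mathrm{Fr}$ is not a scalar.

It remains to replace a link $B$ on $Y$ by an étale link with the same image. Let $B''$ be the maximal intermediate curve of $\pi_1:B\to Y$ that is étale over $Y$. Consider the functions on $B$ whose expansion at every point $b$ lies in the completion of $k(Y)$ at $\pi_1(b)$. They form an unramified extension of $k(Y)$, so they are functions on $B''$.

By versality and 2.2(a), the restriction of $(\pi_2,\alpha)$ to $\widehat B_b$ is pulled back from $\widehat Y_{\pi_1(b)}$ for every $b$. So $\pi_2$ and $\alpha$ descend to $B''$. The map $\pi_2$ is étale on $B''$, because $\pi_2^*D\simeq\pi_1^*D$ is versal there. The $\beta_\lambda$ descend because $B\to B''$ is surjective on fundamental groups. □

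## 6. Proof of the Main Theorem

**6.1. The canonical lift.** The Kodaira–Spencer map of $D$ on $Y$ is an isomorphism. By 2.2(c), for each affine open of $Y$, the pair formed by this open and $D$ has a lift to each $W/p^m$, unique up to a unique isomorphism. These lifts glue and algebraize to a smooth projective curve $\widetilde Y$ over $W$. This is the canonical lift of [Moc] and [Xi].

Let $B$ be an étale link. The lifts of the étale covers $\pi_1$ and $\pi_2$ are both the canonical lift of $(B,\pi_1^*D)$. So $B$ lifts to an étale correspondence of $\widetilde Y$. The sheaves $\mathcal L_\lambda$ and the isomorphisms $\beta_\lambda$ lift uniquely, because the fundamental group of a proper $W$-scheme is that of its special fibre.

Put $K_0:=W[1/p]$ and fix an embedding $\overline K_0\subset\mathbf C$. The group $\pi_1(Y)$ is not abelian, so $Y$ has genus at least $2$. Thus $\widetilde Y(\mathbf C)=\Gamma\backslash\mathfrak H$ for a cocompact lattice $\Gamma\subset PSL_2(\mathbf R)$.

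For $\lambda\ne p$, the sheaf $\mathcal L_\lambda$ gives a representation $\rho_\lambda:\Gamma\to GL_2(\overline{\mathbf Q}_\lambda)$. Let $\Gamma_1\subset\Gamma$ be the inverse image of the image of $\pi_1(C_k)$ in $\pi_1(Y)$. It has finite index. The group $\rho_\lambda(\Gamma_1)$ is Zariski dense in $SL_2$. Its traces lie in $\mathbf Q_\lambda$, by (ii) and the Chebotarev theorem.

**6.2. Superrigidity.** We use two theorems of Margulis ([Ma, Ch. VII, Thm. 5.4 and Ch. IX, §1]). Let $\Gamma^\sharp$ be a dense subgroup of $PSL_2(\mathbf R)$ that contains and commensurates $\Gamma$.

- The lattice $\Gamma$ is arithmetic.
- Let $F_v$ be a local field. A homomorphism $\Gamma^\sharp\to PGL_2(F_v)$ that maps $\Gamma$ to a Zariski dense, unbounded subgroup extends continuously to $PSL_2(\mathbf R)$.

Fix $\lambda\neq p$. Let $\Gamma^\sharp$ be the group of elements $\delta$ of the commensurator of $\Gamma$ for which there is $g_\delta\in PGL_2(\overline{\mathbf Q}_\lambda)$ with
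$$\rho_\lambda(\delta\gamma\delta^{-1})=g_\delta\,\rho_\lambda(\gamma)\,g_\delta^{-1}$$
for all $\gamma$ in some subgroup of finite index of $\Gamma$. The element $g_\delta$ is unique, and $\delta\mapsto g_\delta$ is a homomorphism that extends the projectivization of $\rho_\lambda$.

Each lifted étale link gives a double coset $\Gamma\delta\Gamma\subset\Gamma^\sharp$, which determines the image of the link. By Proposition 5.3, $\Gamma$ has infinite index in $\Gamma^\sharp$. So $\Gamma^\sharp$ is not discrete. The Lie algebra of its closure is normalized by $\Gamma$, so $\Gamma^\sharp$ is dense. Hence $\Gamma$ is arithmetic, attached to a quaternion algebra $\mathfrak B$ over a totally real field $F$.

The entries of $\rho_\lambda(\Gamma)$ generate a finitely generated field $F_0$. Each $g_\delta$ is determined by linear equations over $F_0$, so it lies in $PGL_2(F_0)$. Only finitely many roots of unity have degree at most $2$ over $F_0$. By Zariski density, some element of $\rho_\lambda(\Gamma_1)$ therefore has an eigenvalue that is not a root of unity. By [Ti, Lemma 4.1], there is an embedding $\sigma$ of $F_0$ into a local field for which the projective image of $\Gamma$ is unbounded.

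Superrigidity gives a non-trivial continuous homomorphism from $PSL_2(\mathbf R)$ to $PGL_2$ of this local field. The field is thus archimedean, and over $\mathbf C$ the homomorphism is conjugate to the inclusion. In particular,
$$\sigma(\mathrm{tr}\,\rho_\lambda(\gamma))^2=(\mathrm{tr}\,\gamma)^2\qquad(\gamma\in\Gamma_1).$$
The numbers on the right generate $F$ ([MR, Chs. 3 and 8]). So $F$ embeds into $\mathbf Q_\lambda$. This holds for all $\lambda\ne p$, and the Chebotarev theorem gives $F=\mathbf Q$. The algebra $\mathfrak B$ is indefinite. It is a division algebra because $\Gamma$ is cocompact.

**6.3. End of the proof.** Let $O\subset\mathfrak B$ be a maximal order. By 6.2, some subgroup $\Gamma_2\subset\Gamma_1$ of finite index can be identified with a subgroup of the norm one units of $O$ that are congruent to $1$ modulo $3$. After shrinking $\Gamma_2$ to remove a sign character, the trace of $\rho_\ell$ on $\Gamma_2$ is the reduced trace.

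So $\Gamma_2\backslash\mathfrak H$ maps to the moduli curve of fake elliptic curves with level $3$ structure. On it, $\mathcal L_\ell^\vee$ comes from the pull back $A'$ of the universal family. By the theorem of de Franchis, this map is defined over a finite extension $K_1$ of $K_0$. Thus $A'$ is defined over a finite étale cover $Y'$ of $\widetilde Y_{K_1}$.

As in the first paragraph of the proof of Lemma 2.3, after enlarging $K_1$ we have $H^1(A')\simeq(\mathcal L_\ell^\vee)^{\oplus2}$ on $Y'$. Extend to the function field of $Y'$ the valuation given by the special fibre of $\widetilde Y$. The sheaf $\mathcal L_\ell$ is lisse on $\widetilde Y$, so $A'$ has good reduction at this valuation.

The reduction is an abelian surface with an action of $O$, over a finite extension of $k(Y)$. Over the compositum of that field with $k(C)$, the sheaf $L$ comes from it. By Lemma 2.3, $L$ comes from an elliptic curve or from a fake elliptic curve over the original curve $C$.

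An elliptic curve over a projective curve has constant $j$-invariant, and so has finite geometric monodromy. Hence the second case holds. Finally, the fake elliptic curve has an ordinary fibre by 2.4. Its quaternion algebra acts on the two dimensional rational $p$-adic Tate module of that fibre, so it is split at $p$. □

## 7. Proofs of the corollaries

**7.1. Proof of Corollary 1.2.** If $L$ has infinite monodromy around a point at infinity, Drinfeld's theorem applies (see 1.4). Otherwise the pull back of $L$ to some finite cover extends to the smooth compactification of that cover. We then apply the Main Theorem and Lemma 2.3. □

**7.2. Proof of Corollary 1.3.** We follow the method of [ST]. By the main theorem of that paper, we can assume that the monodromy at infinity is finite. By Lemma 2.3 we may pass to finite covers, enlarge $F$, and invert more primes. So we can assume that $L$ is lisse on a smooth projective curve $\mathcal C$ over $O_F[1/6N\ell]$.

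Specialization of fundamental groups shows that $L$ is of elliptic type on each closed fibre $\mathcal C_{\mathfrak p}$. The Main Theorem gives a fake elliptic curve on it, with a quaternion algebra $\mathfrak B_{\mathfrak p}$ that is split at the residue characteristic.

The geometric fundamental group of $\mathcal C_F$ is topologically finitely generated. So, after changing the base again, there is one finite étale cover $\mathcal C'\to\mathcal C$ whose geometric fibres trivialize the $3$-torsion of all these abelian schemes. We get non-constant maps from $\mathcal C'_{\bar{\mathfrak p}}$ to the reduction of the level $3$ Shimura curve of $\mathfrak B_{\mathfrak p}$. We can assume that they are separable, since removing a Frobenius factor changes the abelian scheme only by an isogeny.

The genus of the Shimura curve is at least $2$, and it tends to infinity with the discriminant. The Riemann–Hurwitz formula therefore bounds both the discriminants and the degrees of the maps. So infinitely many of the maps lie in one connected component of a scheme of morphisms of finite type, for one fixed algebra. This component has a point of characteristic zero.

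By smooth and proper base change, the dimension of the space of geometric homomorphisms from $L$ to the $H^1$ of the pulled back family is constant on this component. It is equal to $2$. Hence $L$ comes from a fake elliptic curve over $\mathcal C'_{\overline F}$, and Lemma 2.3 applies. □
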